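\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\W}{\mathbf W_F}
\newcommand{\g}{\mathfrak g}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Gys}{\mathrm{Gys}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

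\begin{document}

\title{Langlands parameters, temperedness and Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field. We prove that the Fargues--Scholze parameter of every irreducible tempered $G$-representation is the infinitesimal character of a unique bounded Langlands parameter. There is no condition on $G$ or on $p$.

This yields a canonical map from irreducible $G$-representations to Langlands parameters, with their $SL_2$-part. It matches temperedness with boundedness, and it satisfies Borel's functoriality conjecture for all homomorphisms with commutative kernel and cokernel.

The proof is local. It combines a theory of square-integrable sheaves on $\Bun_G$ with a commutation relation between Hecke operators and a Chern class.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

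Let $F$ be a finite extension of $\Q_p$ and let $G = \mc G (F)$ be the group of points of a connected reductive $F$-group. The local Langlands correspondence should attach to every irreducible smooth $G$-representation $\pi$ an L-parameter
\[
\phi_\pi : \W \times SL_2 (\C) \to {}^L G .
\]
Borel \cite[\S 10.3]{Bor} listed the properties expected of this map. One of them concerns an $F$-homomorphism $\eta : \tilde{\mc G} \to \mc G$ with commutative kernel and cokernel:
\begin{equation}\label{eq:Borel}
\text{every constituent of } \eta^* \pi \text{ has L-parameter } {}^L \eta \circ \phi_\pi .
\end{equation}
Solleveld \cite{Sol} refined \eqref{eq:Borel} to a formula with multiplicities. He proved it for the principal series of split groups, for unipotent representations and for inner forms of $GL_n, SL_n, PGL_n$. Bourgeois and Mezo \cite{BoMe} treated Kaletha's supercuspidal L-packets. In each of these cases $\phi_\pi$ comes from an explicit construction. In general \eqref{eq:Borel} could not even be stated unconditionally, because the map $\pi \mapsto \phi_\pi$ was not available. We construct that map for all $G$ and all $\pi$, and we prove \eqref{eq:Borel} for it.

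Fargues and Scholze \cite{FaSc} associate to $\pi$ a semisimple parameter $\lambda_\pi : \W \to {}^L G$. It is supposed to be the infinitesimal character of $\phi_\pi$, where
\[
\lambda_\phi (w) = \phi \big( w, \mr{diag} (\|w\|^{1/2}, \|w\|^{-1/2}) \big) .
\]
In passing from $\phi$ to $\lambda_\phi$ one loses the $SL_2$. A bounded $\phi$ can still be recovered from $\lambda_\phi$, but most semisimple parameters do not come from any bounded $\phi$. Thus the problem is to show that temperedness of $\pi$ forces a weight-monodromy condition on $\lambda_\pi$. This is our main result.

\begin{thmintro}\label{thm:A}
\textup{(see Theorem \ref{thm:temp})}\\
Let $\pi \in \Irr (G)$ be tempered. There exists a bounded L-parameter $\phi$, unique up to $G^\vee$-conjugacy, such that $\lambda_\pi = \lambda_\phi$.
\end{thmintro}

Over local function fields the analogous statement is due to Gan, Harris and Sawin \cite{GHS}; see \cite{LiH} for the comparison with \cite{FaSc}. They globalize $\pi$ and use Deligne's theory of weights on a curve, a method which is not available for a general $p$-adic group. As far as we are aware, over $p$-adic fields Theorem \ref{thm:A} was known only where $\lambda_\pi$ has been compared with another construction. For such comparisons we refer to \cite{FaSc,HKW} for inner forms of $GL_n$, to \cite{DHKZ} and its references for classical groups, and to \cite{CoFe,Fu} for supercuspidal representations of tame groups.

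Let $\Phi ({}^L G)$ be the set of $G^\vee$-conjugacy classes of L-parameters with values in ${}^L G$.

\begin{thmintro}\label{thm:B}
\textup{(see Theorems \ref{thm:map} and \ref{thm:funct})}\\
There is a unique family of maps $\Irr (G) \to \Phi ({}^L G)$, $\pi \mapsto \phi_\pi$, for all connected reductive $F$-groups, with the following properties:
\enuma{
\item the infinitesimal character of $\phi_\pi$ is $\lambda_\pi$;
\item $\pi$ is tempered if and only if $\phi_\pi$ is bounded;
\item the maps respect the Langlands classification.
}
These maps satisfy Borel's conjecture \eqref{eq:Borel} for all $\eta$ and all $\pi$.
\end{thmintro}

Both theorems are derived from a criterion for discreteness. Throughout, square-integrable means square-integrable modulo the centre, with a unitary central character.

\begin{thmintro}\label{thm:C}
\textup{(see Theorem \ref{thm:dich})}\\
Let $\mc G$ be semisimple and let $\pi \in \Irr (G)$ be square-integrable. Then $\phi_\pi$ is discrete, unless it is also the parameter of a square-integrable representation of an inner form of a proper Levi subgroup of the quasi-split form of $\mc G$.
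\end{thmintro}

Let us state what remains open. The exceptional case of Theorem \ref{thm:C} is expected never to occur, but we do not exclude it. For that reason we also do not prove that $\phi_\pi$ is relevant for $G$ when $\mc G$ is not quasi-split. We do not prove that $\pi \mapsto \phi_\pi$ is surjective or has finite fibres, and we construct no enhancements. Of the multiplicity formula in \cite[Conjecture 2]{Sol} we obtain only a numerical consequence (Theorem \ref{thm:funct}.c).

The proof takes place on the stack $\Bun_G$ of $\mc G$-bundles on the Fargues--Fontaine curve. It has three ingredients.

\begin{itemize}
\item \textbf{A commutation relation.}\\
The affine Grassmannian carries a natural class in $H^2$, which acts on Hecke operators. We show that it commutes with a second Hecke operator up to an explicit error: the class of the diagonal times a Casimir tensor of $G^\vee$.

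\item \textbf{Square-integrable sheaves.}\\
We impose Casselman's condition on the exponents of a sheaf on $\Bun_G$. The resulting category is semisimple and stable under Hecke operators. A square-integrable representation extends to such a sheaf, provided that we are not in the exceptional case of Theorem \ref{thm:C}.

\item \textbf{Rigidity.}\\
Objects of a semisimple category cannot be deformed. The commutation relation transfers this rigidity to the parameter, and that implies discreteness.
\end{itemize}

These ideas have precedents. The action of a Chern class on the Satake category goes back to Ginzburg \cite{Gin}. Relations between such operators which involve the class of the diagonal occur, for curves over finite fields, in work of Liu and Wang \cite{LiWa}. That the derived Satake category should let the tangent complex of the stack of parameters act on sheaves is suggested by Beraldo \cite{Ber}. The truncation of exponents along strata is modelled on the weighted cohomology of Goresky, Harder and MacPherson \cite{GHM}.

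The paper is organized as follows. Section \ref{sec:1} collects the results that we use, mainly from \cite{FaSc,HHS}. Sections \ref{sec:2}, \ref{sec:3} and \ref{sec:4} treat the three ingredients, in the above order. In Section \ref{sec:5} we construct $\phi_\pi$, and in Section \ref{sec:6} we establish its functoriality.

\numberwithin{equation}{section}

\section{Langlands parameters and sheaves on $\Bun_G$}
\label{sec:1}

We fix a prime $\ell \neq p$ and an isomorphism between $k = \overline{\Q}_\ell$ and $\C$. Let $\mathbf I_F \subset \W$ be the inertia group, $\Fr$ a geometric Frobenius element and $k(1)$ the character $w \mapsto \|w\|$. We put $\g = \mr{Lie} (G^\vee_\ad)$.

\subsection{Infinitesimal characters} \

The map $\pi \mapsto \lambda_\pi$ is compatible with twists, with central characters, with normalized parabolic induction, and with pullback along homomorphisms that induce an isomorphism of adjoint groups \cite[Theorem I.9.6]{FaSc}. We call a semisimple parameter $\lambda$ \emph{tempered} if $\lambda = \lambda_\phi$ for a bounded L-parameter $\phi$.

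\begin{lem}\label{lem:param}
\enuma{
\item A bounded L-parameter $\phi$ is determined up to conjugacy by $\lambda_\phi$.
\item Suppose that $Z(G^\vee)^{\W}$ is finite and that $\dim \g^\lambda = \dim \g (1)^\lambda$. Then $\lambda = \lambda_\phi$ for a discrete bounded $\phi$.
\item If the image of $\lambda$ in $G^\vee_\ad \rtimes \W$ is tempered and its image in $(G^\vee / G^\vee_\der) \rtimes \W$ is bounded, then $\lambda$ is tempered.
}
\end{lem}
\begin{proof}
The classes of L-parameters with infinitesimal character $\lambda$ correspond to the orbits of $Z_{G^\vee}(\lambda)$ on $\g (-1)^\lambda$, via $N = \mr d \phi \left( \begin{smallmatrix} 0 & 1 \\ 0 & 0 \end{smallmatrix} \right)$ \cite[Proposition 2.2]{GrRe}. There are finitely many orbits \cite[\S 4]{Vog}, so precisely one is open.

(a) For bounded $\phi$, the spaces $\g^\lambda$ and $\g (-1)^\lambda$ are the weight spaces of weights $0$ and $2$ in the $SL_2$-representation $\g^{\phi (\W)}$. Hence $[N,\g^\lambda] = \g (-1)^\lambda$, and $N$ lies in the open orbit.

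(b) By the Killing form $\dim \g (-1)^\lambda = \dim \g (1)^\lambda$. So the open orbit has finite stabilizers, and the corresponding $\phi$ has a finite centralizer. For suitable $n > 0$ the $G^\vee$-component of $\phi (\Fr^n)$ lies in that centralizer. Therefore $\phi$ is bounded.

(c) Take $\phi$ in the open orbit. By the proof of (a) its image in $G^\vee_\ad \rtimes \W$ is bounded. Now use that $G^\vee \to G^\vee_\ad \times G^\vee / G^\vee_\der$ is an isogeny.
\end{proof}

\subsection{Strata and Hecke operators} \
\label{par:Bun}

From here until the end of Section \ref{sec:4}, $\mc G$ is quasi-split. We fix a maximal split torus $\mc A$, with centralizer $\mc T$, and Levi subgroups are assumed to contain $\mc T$. We write $D(-)$ for the six-functor formalism with coefficients in $k$ used in \cite{HHS}, which is obtained from \cite{Sch}. On $\Bun_G$ it is the category $D_{\mr{lis}}$ of \cite{FaSc}. Its objects are simply called sheaves.

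The points of $\Bun_G$ form the Kottwitz set $B(G)$. Every $b \in B(G)$ has finitely many generizations. For a Weyl-invariant norm, the Newton point of a proper generization of $b$ is strictly shorter than the Newton point $\nu_b$. Let $j$ be the inclusion of the open substack formed by the basic points. Sheaves on the stratum of $b$ are complexes of smooth representations of $G_b$, an inner form of the centralizer of $\nu_b$. There are adjoint pairs
\[
i_{b\sharp} \dashv i_b^*, \qquad i_{b!} \dashv i_b^! ,
\]
which we always renormalize by the square root of the modulus character and a shift, as in \cite[Definition 1.1.1]{Han}. The cone of the natural map $i_{b\sharp} \sigma \to i_{b!} \sigma$ is supported on proper generizations of $b$ \cite[\S VII.7]{FaSc}.

A sheaf $A$ is \emph{locally finite} if the total cohomology of every $i_b^* A$ has finite length. It is \emph{finite} if moreover its support is finite, or equivalently if it is compact and universally locally acyclic (ULA). The four functors above preserve finiteness \cite[Theorem 1.3.1]{HHS}.

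Let $X = \mr{Div}^1$ be the space of degree one divisors on the curve. It is proper and cohomologically smooth, with dualizing complex $k(1)[2]$. For a finite set $I$, local systems on $X^I$ are finite dimensional continuous representations of $\W^I$, and their cohomology is continuous group cohomology. If $E$ is a $\W$-representation with Weil--Deligne pair $(r,N)$, then $R\Gamma (\W,E)$ is the fibre of $r(\Fr) - 1$ on the two-term complex
\begin{equation}\label{eq:Herr}
N : E^{r(\mathbf I_F)} \to E^{r(\mathbf I_F)} (-1) .
\end{equation}
In particular it lives in degrees $0,1,2$ and has Euler characteristic zero.

We need the following facts from \cite[Chapters VI and IX]{FaSc} and \cite{Sch}. The geometric Satake equivalence is a fully faithful functor $V \mapsto \IC_V$, from representations of $({}^L G)^I$ to sheaves on the local Hecke stack which are ULA over $X^I$. It sends exterior tensor products to fusion products. The sheaf $\IC_V$ is the kernel of a Hecke operator
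\[
T_V : D(\Bun_G) \to D(\Bun_G \times X^I) ,
\]
with values in the full subcategory of sheaves on $\Bun_G$ with an action of $\W^I$. Forgetting that action, one obtains a monoidal action of $\Rep ({}^L G)$ on $D(\Bun_G)$. It preserves finite sheaves. A stalk of $T_V A$ depends only on $A$ over a finite open set, so $T_V$ also preserves locally finite sheaves.

Excursion operators are endomorphisms of the identity functor of $D(\Bun_G)$. For irreducible $\sigma$ they act on $i_{b!} \sigma$ by evaluation at the composite of $\lambda_\sigma$ with ${}^L G_b \to {}^L G$ \cite[Theorem IX.7.2]{FaSc}. We call that composite the parameter of $\sigma$ in ${}^L G$.

\subsection{Eisenstein series} \

For a Levi subgroup $M$ let $A_M$ be the split part of its centre and put $\mf a_M = X_* (A_M) \otimes \R$. An element $h \in \mf a_M$ determines a parabolic subgroup $Q(h)$, with the roots $\alpha$ for which $\langle \alpha, h \rangle \geq 0$. We write $L(h)$ for its Levi factor.

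For a parabolic subgroup $P$ with Levi factor $M$, let $\Eis_P : D(\Bun_M) \to D(\Bun_G)$ be the normalized Eisenstein functor $\Eis_{P!}$ of \cite{HHS}. Up to shifts, it twists by $\delta_P^{1/2}$, pulls back to $\Bun_P$ and applies the $!$-pushforward to $\Bun_G$. It is transitive and commutes with colimits. It preserves finite sheaves \cite[Theorem 1.2.1]{HHS}. Every $P$-bundle degenerates to its associated $M$-bundle. Hence, for $U \subset B(G)$ open, $\Eis_P (B)$ is supported on $U$ whenever $B$ is supported over $U$.

Let $m \in B(M)$ be basic, with image $b \in B(G)$. By \cite[\S 2.2, in particular Corollary 2.2.5]{HHS}:
\begin{align}
\label{eq:Eis1} & \Eis_P \, i_{m!} = i_{b!} \, I_P && \text{if } b \text{ is basic}, \\
\label{eq:Eis2} & \Eis_{Q(\nu_m)} \, i_{m!} = i_{b!}, \quad \Eis_{Q(-\nu_m)} \, i_{m!} = i_{b\sharp} && \text{if } M = L(\nu_m) .
\end{align}
Here $I_P$ is normalized parabolic induction from $M_m$ to $G_b$, and we fix the sign of Newton points so that \eqref{eq:Eis2} holds. For basic $b$, every parabolic subgroup of $G_b$ arises, up to conjugacy, as in \eqref{eq:Eis1}.

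The group $A_G$ acts by automorphisms on every $\mc G$-bundle, and hence on every sheaf on $\Bun_G$. This action commutes with Eisenstein functors. It also commutes with Hecke operators, because on $\IC_V$ it factors through the connected positive loop group.

The next lemma follows Braverman and Gaitsgory \cite{BrGa}. See \cite{Ham} for Borel subgroups in our setting; a general treatment is announced in \cite{HHS}.

\begin{lem}\label{lem:filt}
Let $Q$ be a parabolic subgroup with Levi factor $L$, and let $B$ be a finite sheaf on $\Bun_L$ on which $A_L$ acts by a character $\omega$. Then $T_V \Eis_Q (B)$ is a finite successive extension of sheaves $\Eis_Q (B_n)$, where $B_n$ is finite and $A_L$ acts on $B_n$ by $\omega$.
\end{lem}
\begin{proof}
By base change, $T_V \Eis_Q (B)$ is a $!$-pushforward from the stack $\mc Y$ of $Q$-bundles together with a modification of the induced $\mc G$-bundle. The affine Grassmannian $\Gr_G$ is stratified by the parts $\Gr_Q^n$ of $\Gr_Q$ of given degree $n$ \cite[\S VI.3]{FaSc}. Finitely many of these meet the support of $\IC_V$. Accordingly, $\mc Y$ is stratified by the stacks $\mc Y^n$ of modifications of $Q$-bundles of degree $n$. Excision gives a finite filtration, with one graded piece for each $\mc Y^n$.

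Map $\mc Y^n$ to the stack which remembers only the modified $Q$-bundle and the induced modification of $L$-bundles. This map is a twisted form of $\Gr_Q^n \to \Gr_L^n$. The sheaf $B \otimes \delta_Q^{1/2}$ is pulled back from its target. The $!$-pushforward of $\IC_V$ along it is the constant term of $\IC_V$, which up to a shift is the Satake sheaf of a representation $V_n$ of ${}^L L$ \cite[\S VI.7]{FaSc}. By the projection formula and base change, the $n$-th graded piece is $\Eis_Q (B_n)$, where up to shifts
\[
B_n = \delta_Q^{-1/2} \otimes T_{V_n} (\delta_Q^{1/2} \otimes B) .
\]
This sheaf has the stated properties.
\end{proof}

\section{A Chern class on the Hecke stack}
\label{sec:2}

Let $K = G^\vee_\ad \rtimes \Gamma$, where $\Gamma$ is the finite quotient through which $\W$ acts on $G^\vee$. In this section $V$ and $U$ are representations of $K$. Their Satake sheaves are supported on the neutral component $\Hck^0$ of the local Hecke stack over $X$. No signs intervene in their commutativity constraint.

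\begin{lem}\label{lem:class}
There exists a class $c \in H^2 (\Hck^0, k(1))$ with the following properties.
\enuma{
\item It vanishes on trivial modifications, and it is additive for the composition of modifications at the same point of $X$.
\item Let $\mu, \nu \in X_* (\mc A)$ lie in the coroot lattice, and let $\mc L$ be a line bundle on the formal neighbourhood of $x \in X$. The value of $c$ on the modification
\[
\mu (\mc L) \dashrightarrow \mu (\mc L) \otimes \nu (\mc O (x))
\]
is $a_\nu + \beta (\mu,\nu) \, c_1 (\mc L |_x)$. Here $a_\nu \in H^2 (X,k(1))$ depends only on $\nu$, and $\beta$ is a Weyl- and Galois-invariant bilinear form on the coroot lattice which is nonzero on every simple factor.
}
\end{lem}
\begin{proof}
The projection $q : \Hck^0 \to B L^+ \mc G$ has a section, given by the trivial modifications. Its geometric fibres are paved by Iwahori orbits, which are iterated fibrations in affine lines \cite[\S VI.5]{FaSc}. There is one orbit of dimension zero. There is one orbit of dimension one for each simple factor of $\mc G_{\overline F}$, and its closure is a $\mathbb P^1$. So $q_* k = k$, $R^1 q_* k = 0$, and $R^2 q_* k (1)$ is the permutation local system on the simple factors. By the Leray spectral sequence there is a unique class $c$ which vanishes on the section and has degree one on each of these projective lines.

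(a) Via the middle bundle, the stack of pairs of composable modifications fibres over $B L^+ \mc G$. The fibre is a product of two Grassmannians. By the K\"unneth formula, a class in $H^2$ vanishes as soon as it vanishes on the two substacks where one of the modifications is trivial. The defect of additivity does so.

(b) Over a geometric point of $X$, restrict $c$ to the $\mc T$-fixed point of the Grassmannian indexed by $\nu$. This gives an element
\[
\beta (\cdot ,\nu) \in H^2 (B \mc T, k(1)) = X^* (\mc T) \otimes k .
\]
It is additive in $\nu$ by (a). It is Weyl- and Galois-equivariant because $c$ lives on $\Hck^0$. Let $\theta$ be the highest root of a simple factor. On the corresponding $\mathbb P^1$ the torus $\mc T$ acts through $\theta$, and the fixed points are indexed by $0$ and by one of $\pm \theta^\vee$. The restrictions of an equivariant class of degree one to these two points differ by $\pm \theta$. Hence $\beta (\cdot, \theta^\vee) = \pm \theta \neq 0$. The formula follows from $H^2 (B L^+ \mc A, k(1)) = H^2 (X,k(1)) \oplus X^* (\mc A) \otimes k$.
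\end{proof}

Cup product with $c$ defines morphisms
\[
c_U : \IC_U \to \IC_U (1)[2] ,
\]
natural in $U$. Now we consider modifications at two points $(x_1,x_2) \in X^2$. Tate twists on $X^2$ will be pulled back from the second factor. The fusion product $\IC_{V \boxtimes U}$ is the pushforward from a convolution stack in two ways: one can modify first at $x_1$ and then at $x_2$, or in the opposite order. Both convolution stacks map to $\Hck^0$, by recording the modification at $x_2$. Cup product with the pullback of $c$ gives two morphisms
\[
c_{V,U}, \; c'_{V,U} : \IC_{V \boxtimes U} \to \IC_{V \boxtimes U} (1)[2] .
\]

Let $\Delta : X \to X^2$ be the diagonal. As $\Delta^! k(1)[2] = k$, there are natural maps $k \to \Delta_* k \to k(1)[2]$. Their composite is the class $[\Delta]$. For a sheaf $\mc F$ on a stack over $X^2$ and an endomorphism $\Omega$ of $\Delta^* \mc F$ we define
\[
\Gys (\Omega) : \mc F \to \mc F \otimes \Delta_* k \xrightarrow{\;\Omega\;} \mc F \otimes \Delta_* k \to \mc F (1)[2] .
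\]
This construction commutes with pullbacks, $!$-pushforwards and tensor products over $X^2$.

\begin{prop}\label{prop:comm}
There exists a nondegenerate $K$-invariant tensor $\Omega \in \g \otimes \g$ such that, for all $V,U \in \Rep (K)$,
\[
c_{V,U} - c'_{V,U} = \Gys (\Omega) .
\]
Here $\Omega$ acts on $\Delta^* \IC_{V \boxtimes U} = \IC_{V \otimes U}$ through its action on $V \otimes U$.
\end{prop}
\begin{proof}
Fix a map $k \to k(1)[2]$ on $\Hck^0$ which represents $c$. Away from the diagonal both convolution stacks are canonically $\Hck^0 \times \Hck^0$, and both maps to $\Hck^0$ are the second projection. So $c_{V,U} - c'_{V,U}$ comes with a trivialization away from the diagonal. Thereby it lifts canonically to a map
\[
\Delta^* \IC_{V \boxtimes U} \to \Delta^! \IC_{V \boxtimes U} (1)[2] .
\]
Since $\IC_{V \boxtimes U}$ is ULA over $X^2$, both sides are $\IC_{V \otimes U}$. By the Satake equivalence the lift is an element $\Omega_{V,U} \in \End_K (V \otimes U)$. It is natural in $V$ and $U$, and
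\[
c_{V,U} - c'_{V,U} = \Gys (\Omega_{V,U}) .
\]

Suppose that $V = V_1 \otimes V_2$. We can move the modification at $x_2$ past the two modifications at $x_1$ one at a time. The change at each step, with its trivialization, is the convolution of $c_{V_i,U} - c'_{V_i,U}$ with the identity of the remaining Satake sheaf. Hence
\[
\Omega_{V_1 \otimes V_2, U} = \Omega_{V_1,U} + \Omega_{V_2,U} .
\]
For $U = U_1 \otimes U_2$ we first use Lemma \ref{lem:class}.a to write $c$ as the sum of the classes of the two modifications at $x_2$. That identity does not involve $x_1$, so it respects the trivializations. Moving the modification at $x_1$ past these two, we find
\[
\Omega_{V, U_1 \otimes U_2} = \Omega_{V,U_1} + \Omega_{V,U_2} .
\]
By Tannaka duality the family $\Omega_{V,U}$ therefore comes from an element $\Omega \in (\g \otimes \g)^K$.

Such an element is a linear combination of the Casimir tensors of the simple factors of $\g$, with coefficients that are constant on $\Gamma$-orbits. Fix one orbit, and let $\nu \in X_* (\mc A)$ be the sum of the positive coroots of $\mc G$ in its factors. Let $V = U$ be irreducible for $G^\vee_\ad$, with highest weight $\nu$. Let $a$ be the scalar by which $\Omega$ acts on the constituent of $V \otimes U$ of highest weight $2 \nu$. It suffices to show that $a \neq 0$.

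Consider the section over $X^2$ given by the modification from the trivial bundle to $\nu (\mc O (x_1 + x_2))$. Over it the two convolution maps, restricted to the supports of our sheaves, are isomorphisms. The sheaf $\IC_{V \boxtimes U}$ pulls back to a shifted local system of rank one. Pulling back our identity and using Lemma \ref{lem:class}.b, we obtain
\[
\beta (\nu,\nu) \, c_1 \big( \mc O (x_1) |_{x_2} \big) = a \, [\Delta] \qquad \text{in } H^2 (X^2, k(1)) .
\]
Here $\beta (\nu,\nu) \neq 0$. For a fixed geometric point $x_1$ we have $\mc O (x_1) \cong \mc O (1)$. The line bundle $\mc O (1) |_{x_2}$ on $X = \mr{Spd}\, \breve F / \varphi^{\mathbb Z}$ is obtained from the trivial one by letting $\varphi$ act through $\varpi_F^{\pm 1}$, for a uniformizer $\varpi_F$. Its Chern class in
\[
H^2 (\W, k(1)) = H^1 \big( \mathbb Z, H^1 (\mathbf I_F, k(1)) \big)
\]
is, up to a sign, the Kummer class of $\varpi_F$. That is nonzero, so $a \neq 0$.
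\end{proof}

\section{Square-integrable sheaves}
\label{sec:3}

In Sections \ref{sec:3} and \ref{sec:4} we assume that the centre of $\mc G$ is anisotropic. Then $B(G)$ has finitely many basic points.

\subsection{Exponents} \

Let $\rho$ be an irreducible representation of an inner form of $M$, with central character $\omega_\rho$. Its exponent $e(\rho) \in \mf a_M^*$ is defined by
\[
|\omega_\rho (h(t))| = \|t\|^{\langle e(\rho), h \rangle} \qquad h \in X_* (A_M), \; t \in F^\times .
\]
Let $H \supset M$ be a Levi subgroup and let $P$ be a parabolic subgroup of $H$ with Levi factor $M$. We write $C_P \subset \mf a_M$ for the closed cone on which the roots of $P$ are nonnegative.

Let $\sigma$ be an irreducible representation of an inner form of $H$, with unitary central character. Casselman's criterion \cite[\S VII.1]{Ren} says that $\sigma$ is square-integrable if and only if
\begin{equation}\label{eq:Cas}
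e(\rho) < 0 \quad \text{on } C_P \setminus \mf a_H
\end{equation}
for every $P$ and every supercuspidal constituent $\rho$ of the normalized Jacquet module $r_{\overline P} (\sigma)$. Let $Z$ be a complex whose total cohomology has finite length. By Bernstein's second adjointness, for supercuspidal $\rho$:
\begin{equation}\label{eq:adj}
\RHom (I_P \rho, Z) \neq 0 \; \Longleftrightarrow \; \rho \text{ occurs in the cohomology of } r_{\overline P} (Z) .
\end{equation}

Let $0 \neq h \in \mf a_T$. We call a finite sheaf on $\Bun_{L(h)}$ \emph{$h$-positive} if $\langle e(\sigma), h \rangle \geq 0$ for all irreducible constituents $\sigma$ of its stalks. Let $U \subset B(G)$ be open. We say that a locally finite sheaf $A$ on $\Bun_G$ is \emph{square-integrable over $U$} if
\[
\RHom \big( \Eis_{Q(h)} (B), A \big) = 0
\]
for every $h \neq 0$ and every $h$-positive $B$ supported over $U$. This depends only on the restriction of $A$ to $U$. For $U = B(G)$ we just say that $A$ is square-integrable.

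By a \emph{cuspidal datum over} $b \in B(G)$ we mean a triple $(M,m,\rho)$, where $m \in B(M)$ is basic with image $b$ and $\rho \in \Irr (M_m)$ is supercuspidal. For a parabolic subgroup $P \subset G$ with Levi factor $M$ we put
\[
E_P (A) = \RHom \big( \Eis_P (i_{m!} \rho), A \big) .
\]
We call $P$ \emph{bad} for $\rho$ if $\langle e(\rho), h \rangle \geq 0$ for some $0 \neq h \in C_P$.

\begin{lem}\label{lem:cusp}
A locally finite sheaf $A$ is square-integrable over $U$ if and only if $E_P (A) = 0$ for all cuspidal data over points of $U$ and all bad $P$.
\end{lem}
\begin{proof}
If $h$ shows that $P$ is bad, then $P \subset Q(h)$ and $\Eis_{P \cap L(h)} (i_{m!} \rho)$ is $h$-positive. This gives one implication.

For the converse we may take $B = i_{d!} \sigma$, with $d \in B(L(h))$ and $\sigma$ irreducible. Let $P'$ run through the parabolic subgroups which have the Levi subgroup of the cuspidal support of $\sigma$ as a Levi factor. The map $\bigoplus_{P'} I_{P'} r_{\overline{P'}} (\sigma) \to \sigma$ is surjective. Repeating this with the kernel, we obtain a left resolution of $\sigma$ by finite extensions of representations $I_{P'} \rho$, with $\rho$ in the cuspidal support of $\sigma$. By \eqref{eq:Eis1}, \eqref{eq:Eis2} and transitivity,
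\[
\Eis_{Q(h)} (i_{d!} I_{P'} \rho) = \Eis_P (i_{m!} \rho)
\]
for some $m$ over $d$ and some $P \subset Q(h)$. Since $\langle e(\rho), h \rangle = \langle e(\sigma), h \rangle \geq 0$, this $P$ is bad. As $\Eis_{Q(h)} i_{d!}$ commutes with colimits, the lemma follows.
\end{proof}

\begin{prop}\label{prop:ss}
Let $\mc C$ be the full subcategory of square-integrable sheaves.
\enuma{
\item $\mc C$ is stable under all Hecke operators.
\item The functor $j^*$ is fully faithful on $\mc C$.
\item Let $\Pi$ be the set of irreducible square-integrable representations $\pi$, of the groups $G_b$ with $b$ basic, such that $\pi = j^* A_\pi$ for some $A_\pi \in \mc C$. Then $\RHom (A_\pi, A_{\pi'})$ is $k$ for $\pi = \pi'$ and $0$ otherwise. Every object of $\mc C$ is a finite direct sum of shifts of sheaves $A_\pi$.
}
\end{prop}
\begin{proof}
(a) Square-integrability can be tested with the sheaves $B = i_{d!} \sigma$ for irreducible $\sigma$. The functor $T_{V^*}$ is left adjoint to $T_V$, so we can apply Lemma \ref{lem:filt}.

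(b) Let $A, A' \in \mc C$ and let $b$ be non-basic. Apply the definition with $h = \pm \nu_b$ and use \eqref{eq:Eis2}. It follows that all constituents of $i_b^! A'$ have $\langle e, \nu_b \rangle < 0$, while all constituents of $i_b^* A$ have $\langle e, \nu_b \rangle > 0$. Their central characters differ, so $\RHom (i_b^* A, i_b^! A') = 0$. Adding the non-basic strata one at a time, we get $\RHom (A,A') = \RHom (j^* A, j^* A')$.

(c) Let $A \in \mc C$. By Lemma \ref{lem:cusp}, \eqref{eq:Eis1}, \eqref{eq:adj} and \eqref{eq:Cas}, all constituents of $j^* A$ are square-integrable. For a group with compact centre, the higher Ext groups between irreducible square-integrable representations vanish \cite{Mey}. Hence $j^* A$ is a finite direct sum of shifts of such representations. Now use (b) and the fact that $\mc C$ is closed under direct summands.
\end{proof}

\subsection{Extension across a stratum} \

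At a non-basic point, square-integrability imposes one condition for every bad parabolic subgroup. The next lemma shows that these conditions are largely equivalent.

\begin{lem}\label{lem:wall}
Let $A$ be square-integrable over the set $U'$ of proper generizations of $b$. Let $(M,m,\rho)$ be a cuspidal datum over $b$ and put $H = L(\nu_m)$. Let $P,P' \subset G$ be parabolic subgroups with Levi factor $M$ such that $P \cap H = P' \cap H$. Suppose that $C_P$ and $C_{P'}$ are joined by a segment in $\mf a_M \setminus \{0\}$ on which $e(\rho) \geq 0$. Then $E_P (A) \cong E_{P'} (A)$.
\end{lem}
\begin{proof}
The segment lies in the convex cone $C_{P \cap H}$. That cone is covered by the finitely many closed sets $C_{P''}$ with $P'' \cap H = P \cap H$. Since the segment is connected, we may assume that one of its points $h$ lies in $C_P \cap C_{P'}$. A minimal gallery from $P$ to $P'$ only crosses walls which separate $P$ from $P'$. Those walls contain $h$ and do not belong to roots of $H$. So we may also assume that $P$ and $P'$ are adjacent.

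Then $P$ and $P'$ generate a parabolic subgroup $Q_1 \subset Q(h)$, and $M$ is maximal in its Levi factor $L_1$. Further $\nu_m$ is not central in $L_1$. Let $d \in B(L_1)$ be the image of $m$. By \eqref{eq:Eis2} for $L_1$, the sheaves $\Eis_P (i_{m!} \rho)$ and $\Eis_{P'} (i_{m!} \rho)$ are, in some order,
\[
\Eis_{Q_1} (i_{d\sharp} \rho) \quad \text{and} \quad \Eis_{Q_1} (i_{d!} \rho) .
\]
The cone $B_1$ of $i_{d\sharp} \rho \to i_{d!} \rho$ is finite, and $A_{L_1}$ acts on the constituents of its stalks by $\omega_\rho$. It is supported on proper generizations of $d$. These have shorter Newton points than $d$, so they lie over $U'$. Thus $\Eis_{Q_1 \cap L(h)} (B_1)$ is $h$-positive and supported over $U'$. We conclude that $\RHom (\Eis_{Q_1} (B_1), A) = 0$.
\end{proof}

\begin{prop}\label{prop:ext}
Let $b_0$ be basic and let $\pi \in \Irr (G_{b_0})$ be square-integrable. Suppose that no square-integrable representation of a group $G_b$ with $b$ non-basic has parameter $\lambda_\pi$ in ${}^L G$. Then $\pi \in \Pi$.
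\end{prop}
\begin{proof}
Enumerate the non-basic points so that every point comes after its proper generizations. This exhausts $B(G)$ by finite open sets. On these we construct compatible square-integrable sheaves, such that all constituents of their stalks have parameter $\lambda_\pi$. They glue to the desired $A_\pi$. Over the basic locus we take $i_{b_0 !} \pi$, which is square-integrable there by Lemma \ref{lem:cusp}, \eqref{eq:Eis1}, \eqref{eq:adj} and \eqref{eq:Cas}.

Suppose that $A'$ has been constructed on one of these open sets, and extend it by zero. Let $b$ be the next point. The complex $Z = i_b^! A'$ has cohomology of finite length. Its constituents have parameter $\lambda_\pi$, because sheaves with different parameters are orthogonal. Decompose
\[
Z = Z_- \oplus Z_0 \oplus Z_+
\]
according to the sign of $\langle e, \nu_b \rangle$, and let $A$ be the cone of $i_{b!} Z_+ \to A'$. Then $A$ extends $A'$, and
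\[
i_b^! A = Z_- \oplus Z_0, \qquad i_b^* A = Z_+ [1] .
\]
Consider a cuspidal datum $(M,m,\rho)$ over $b$. Write $\nu = \nu_m$ and $H = L(\nu)$, so that $H_m = G_b$. For a parabolic subgroup $R \subset H$ with Levi factor $M$, let $P_\pm$ be its inverse image in $Q(\pm \nu)$. By \eqref{eq:Eis1} and \eqref{eq:Eis2}
\begin{equation}\label{eq:pm}
E_{P_+} (A) = \RHom (I_R \rho, Z_- \oplus Z_0), \qquad E_{P_-} (A) = \RHom (I_R \rho, Z_+ [1]) .
\end{equation}

We claim that $Z_0 = 0$. Suppose that $\sigma$ is a constituent of $Z_0$, and let $\rho$ be any supercuspidal constituent of any Jacquet module $r_{\overline R} (\sigma)$. Then $\langle e(\rho), \nu \rangle = 0$. By \eqref{eq:adj} and \eqref{eq:pm}, $E_{P_+} (A) \neq 0$ and $E_{P_-} (A) = 0$. Assume that $\langle e(\rho), h \rangle \geq 0$ for some $h \in C_R \setminus \R \nu$. Choose $P$ with $P \cap H = R$ and $h \in C_P$. Lemma \ref{lem:wall}, for the segments $[\nu,h]$ and $[h,-\nu]$, gives
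\[
E_{P_+} (A) \cong E_P (A) \cong E_{P_-} (A) ,
\]
a contradiction. So $e(\rho) < 0$ on $C_R \setminus \R \nu$. As $C_R$ contains the vector space $\mf a_H$, this forces $\mf a_H = \R \nu$. Hence $\sigma$ has a unitary central character, and by \eqref{eq:Cas} it is square-integrable. This contradicts our hypothesis and proves the claim.

It remains to check the condition of Lemma \ref{lem:cusp} at $b$. Let $0 \neq h \in C_P$ satisfy $\langle e(\rho), h \rangle \geq 0$, and put $R = P \cap H$. Choose the sign so that $\langle e(\rho), \pm \nu \rangle \geq 0$. When $h \in \R \nu$ we take the sign for which $\pm \nu$ is a positive multiple of $h$. Lemma \ref{lem:wall} for the segment $[h, \pm \nu]$ gives $E_P (A) \cong E_{P_\pm} (A)$. The latter vanishes by \eqref{eq:pm}, by $Z_0 = 0$ and by a comparison of central characters.
\end{proof}

\section{Rigidity of parameters}
\label{sec:4}

The goal of this section is the following result.

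\begin{thm}\label{thm:rigid}
For every $\pi \in \Pi$, the parameter $\lambda_\pi$ is the infinitesimal character of a discrete bounded L-parameter.
\end{thm}

\subsection{Hecke operators on $\mc C$} \

By Proposition \ref{prop:ss}, an object $B$ of $\mc C$ with an action of $\W^I$ amounts to a finitely supported family, indexed by $\Pi$, of bounded complexes of local systems on $X^I$. The entry at $\pi'$ is $\RHom (j_! \pi', B)$. In particular, for $V \in \Rep (K)$:
\begin{equation}\label{eq:matrix}
T_V A_\pi = \bigoplus\nolimits_{\pi'} A_{\pi'} \boxtimes M_V (\pi',\pi) \qquad \text{on } \Bun_G \times X ,
\end{equation}
and $c_V$ acts through morphisms $M_V (\pi',\pi) \to M_V (\pi',\pi)(1)[2]$. The sheaf $j_! \pi'$ is compact. So $\RHom (j_! \pi', -)$ is the tensor product with its Bernstein--Zelevinsky dual, followed by $!$-pushforward \cite[\S VII.7]{FaSc}. This functor commutes with $\Gys$, and therefore Proposition \ref{prop:comm} holds for the entries of $T_{V \boxtimes U} A_\pi$.

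A \emph{splitting} of $B$ is an isomorphism of every entry with the direct sum of its shifted cohomology sheaves, inducing the identity on cohomology. Let $\End^* (B)$ be the graded endomorphism algebra of $B$ in $\mc C$, on which $\W^I$ acts by conjugation. Given a splitting, a morphism $f : B \to B(t)[n]$ over $X^I$ has components
\[
f^i \in H^i \big( \W^I, \End^{n-i} (B) (t) \big) ,
\]
and composition becomes the cup product. The component $f^0$ is the underlying morphism in $\mc C$, so it does not depend on the splitting.

We also regard $T_V$ as an endofunctor of the semisimple graded category $\mc C$. The graded linear endofunctors of $\mc C$ are matrices of graded vector spaces. They form an abelian category in which composition is exact. Natural transformations of odd degree are subject to the Koszul sign rule. The elements $w \in \W$ and the $c_U^0$ are natural endomorphisms of $T_U$, of degrees $0$ and $2$. By Lemma \ref{lem:class}.a
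\begin{equation}\label{eq:der}
c^0_{U \otimes U'} = c_U^0 T_{U'} + T_U c^0_{U'} .
\end{equation}

The symmetry of $\Rep (K)$ provides flips $T_U T_V \cong T_V T_U$. Call a subfunctor $\mc F \subset T_U$ \emph{stable} if for every $V$ the flip maps $\mc F T_V$ onto $T_V \mc F$. A quotient of two stable subfunctors inherits flips. Call a natural transformation between such quotients \emph{central} if it commutes with the flips. Kernels and images of central transformations of even degree are stable. Every $w \in \W$ is central, because the flip is $\W^2$-equivariant.

\begin{lem}\label{lem:odd}
Let $\mc F_2 \subset \mc F_1 \subset T_U$ be stable subfunctors and put $\mc F = \mc F_1 / \mc F_2$. Every central transformation $o : \mr{id} \to \mc F$ of odd degree is zero.
\end{lem}
\begin{proof}
By stability, the action of the symmetric group $S_n$ on $T_U^n = T_{U^{\otimes n}}$ induces an action on the subquotient $\mc F^n$. Let $s$ be the transposition on $\mc F^2$. Centrality gives $s \circ o \mc F = \mc F o$. Since $o$ is odd and natural,
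\[
s \circ o \mc F \circ o = \mc F o \circ o = - o \mc F \circ o .
\]
Hence the $n$-fold product $o^n : \mr{id} \to \mc F^n$ lands in the part on which $S_n$ acts by the sign character. That part is a subquotient of $T_{\wedge^n U}$, so $o^n = 0$ for $n > \dim U$.

On the other hand, if $o$ is nonzero on a simple object $A_\pi$, then it is split injective on $A_\pi$. So is $o^n = \mc F (o^{n-1}) \circ o$, by induction on $n$.
\end{proof}

\begin{lem}\label{lem:split}
The transformation $c_U^0$ is central. Every $T_U A_\pi$ admits a splitting for which $c_U^1 = 0$.
\end{lem}
\begin{proof}
As $\W$ has cohomological dimension two, the only obstruction to splitting $T_U A$, for $A \in \mc C$, is the Postnikov class
\[
\kappa (A) \in H^2 \big( \W, \End^{-1} (T_U A) \big) .
\]
This class is compatible with direct sums and with tensor products by graded vector spaces. So it is natural in $A$, and the Postnikov class of $T_V T_U A$ is $T_V \kappa (A)$. Here $\W$ acts only through $T_U$. The flip is an isomorphism of $\W$-equivariant objects, so it identifies $\kappa (T_V A)$ with $T_V \kappa (A)$.

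By adjunction, $\W$-equivariantly,
\begin{equation}\label{eq:End}
\End^* (T_U A) = \Hom^* (A, T_{U^* \otimes U} A) .
\end{equation}
The projector onto the $r(\mathbf I_F)$-invariants and the operators $N$ and $r(\Fr)$ in \eqref{eq:Herr} are functorial, hence central. So $H^i (\W, T_{U^* \otimes U})$ is a quotient of stable subfunctors of $T_{U^* \otimes U}^{\oplus 2}$. We have just seen that $\kappa$ is a central transformation of degree $-1$ from the identity to $H^2 (\W, T_{U^* \otimes U})$. By Lemma \ref{lem:odd} it vanishes.

Thus all the complexes $M_U (\pi',\pi)$ split. By \eqref{eq:matrix} the entries of $T_{V \boxtimes U} A$ are direct sums of exterior products of such complexes, so they split as well. For local systems $\Gys$ maps $H^i (\W,-)$ to $H^{i+2} (\W^2,-)$. Therefore
\begin{equation}\label{eq:Gys}
\Gys (\Omega)^0 = 0, \qquad \Gys (\Omega)^1 = 0, \qquad \Gys (\Omega)^2 = \Gys (\Omega^0) .
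\end{equation}
By Proposition \ref{prop:comm}, $c_{V,U}$ and $c'_{V,U}$ have the same components in degrees $0$ and $1$, for any one splitting. In degree $0$ this says that $c_U^0$ is central.

A change of the splitting of $T_U A$ by $1 + a^1 + a^2$ replaces $c_U^1$ by $c_U^1 + [a^1, c_U^0]$. Let $l(A)$ be the class of $c_U^1$ in
\[
H^1 \big( \W, \End^1 (T_U A)(1) \big) \big/ \big[ c_U^0, H^1 (\W, \End^{-1} (T_U A)) \big] .
\]
It does not depend on the splitting, and it is natural in $A$. Restrict the above equality in degree $1$ to the second factor of $\W^2$. That shows that the flip identifies $l(T_V A)$ with $T_V l(A)$. By \eqref{eq:der}, the bracket with $c_U^0$ corresponds under \eqref{eq:End} to the central transformation $c^0_{U^* \otimes U}$. Hence $l$ is a central transformation of degree $1$, of the kind considered in Lemma \ref{lem:odd}. So $l = 0$, and we can adjust the splittings to achieve $c_U^1 = 0$.
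\end{proof}

\subsection{Specialization to a parameter} \

We fix $\pi \in \Pi$ and write $A = A_\pi$, $\lambda = \lambda_\pi$.

\begin{prop}\label{prop:spec}
There exist a continuous homomorphism $\psi : \W \to K(k)$ and an element $y \in \g (1)^{\psi (\W)}$ with the following properties, where $\W$ acts on $\g$ through $\psi$.
\enuma{
\item The semisimplification of $\g$ is isomorphic to $\mr{Ad} \circ \lambda$.
\item The map $\ad (y) : H^i (\W,\g) \to H^i (\W,\g (1))$ is surjective for $i = 0,1$.
}
\end{prop}
\begin{proof}
Consider the graded algebra with $K$-action
\[
\mc B = \bigoplus\nolimits_{V \in \Irr (K)} V^* \otimes \Hom^* (A, T_V A) .
\]
Its product is determined by the requirement that, under the identifications
\[
\Hom^* (T_V A, T_{V'} A) = \big( \Hom_k (V,V') \otimes \mc B \big)^K ,
\]
composition becomes matrix multiplication. Then $T_U (f)$ corresponds to $1_U \otimes f$.

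Let $\alpha$ be a central endomorphism of $T_V$ of even degree. Naturality of $\alpha$ with respect to a morphism $f : A \to T_U A [n]$ says that the matrix entries of $\alpha_A$ commute with those of $f$. So the entries of the $w \in \W$ and of the $c_V^0$ lie in the centre of $\mc B$.

The algebra $\mc B$ is nonzero and has countable dimension, while $k$ is uncountable. By Schur's lemma its centre acts by scalars on any simple $\mc B$-module. A suitable matrix coefficient of such a module is a linear map $\epsilon : \mc B \to k$ with
\[
\epsilon (1) = 1, \qquad \epsilon (z b) = \epsilon (z) \epsilon (b) \quad \text{for } z \text{ central and } b \in \mc B .
\]
We apply $\epsilon$ to matrices entrywise. The operators $\epsilon (w) \in \End (V)$ are natural in $V$, compatible with tensor products and multiplicative in $w$. They depend continuously on $w$, as $\End^0 (T_V A)$ has finite dimension. By Tannaka duality they define $\psi$. Likewise, by \eqref{eq:der}, the operators $\epsilon (c_V^0)$ define an element $y$ of $\g$. It is $\W$-invariant in $\g (1)$.

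(a) The trace of the matrix of $w$ on $T_V A$ is an excursion operator on $A$. As $\End (A) = k$ and $A$ restricts to $\pi$, it is the scalar $\mr{tr} (\lambda (w), V)$. Applying $\epsilon$, we find $\mr{tr} (\psi (w), V) = \mr{tr} (\lambda (w), V)$.

(b) Take $V = U = \g$, and choose splittings as in Lemma \ref{lem:split}. By \eqref{eq:matrix}, the two orders of the modifications give two expressions for the entry of $B = T_{V \boxtimes U} A$ at $\pi''$:
\[
\bigoplus\nolimits_{\pi'} M_V (\pi',\pi) \boxtimes M_U (\pi'',\pi') \; \cong \;
\bigoplus\nolimits_{\pi'} M_V (\pi'',\pi') \boxtimes M_U (\pi',\pi) .
\]
On the left $c_{V,U}$ acts as $\bigoplus \mr{id} \boxtimes c_U$, and on the right $c'_{V,U}$ acts in that way. Each side gives a splitting of $B$. In these respective splittings
\[
c_{V,U} = c^0 + c^2, \qquad c'_{V,U} = c^0 + c'^2 ,
\]
without components in degree $1$. The classes $c^2$ and $c'^2$ are inflated from the second factor of $\W^2$, with coefficients that are invariant under the first factor. The two splittings differ by an automorphism
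\[
R = 1 + R^1 + R^2 + \cdots, \qquad R^i \in H^i \big( \W^2, \End^{-i} (B) \big) .
\]
Now Proposition \ref{prop:comm} reads $R (c^0 + c^2) - (c^0 + c'^2) R = R \, \Gys (\Omega)$. By \eqref{eq:Gys}, the component of this identity in degree $2$ is
\begin{equation}\label{eq:key}
\Gys (\Omega^0) = [R^2, c^0] + c^2 - c'^2 .
\end{equation}

Compose $\epsilon : \End^* (B) \to \End (V) \otimes \End (U)$ with a $K$-equivariant retraction $\End (\g) \to \g$ in both factors. We obtain a $\W^2$-equivariant map
\[
\End^* (B) \to \g \boxtimes \g .
\]
It sends $\Omega^0$ to $\Omega$, and it turns the bracket with $c^0$ into $1 \otimes \ad (y)$. We apply it to \eqref{eq:key}, and get an identity in
\[
H^2 \big( \W^2, \g \boxtimes \g (1) \big) = \bigoplus\nolimits_{i=0}^2 H^{2-i} (\W,\g) \otimes H^i (\W, \g (1)) .
\]
The images of $c^2$ and $c'^2$ lie in the summand with $i = 2$. So for $i = 0,1$ the $i$-th component of $\Gys (\Omega)$ lies in
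\[
H^{2-i} (\W,\g) \otimes \ad (y) H^i (\W,\g) .
\]
But $\Omega$ identifies $\g$ with its dual, and $\Gys (\Omega)$ is the class of the diagonal with coefficients in $\g$. By Poincar\'e duality on $X$, that is, by Tate duality, each of its K\"unneth components is a nondegenerate tensor. Hence $\ad (y) H^i (\W,\g) = H^i (\W,\g (1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Take $\psi$ and $y$ from Proposition \ref{prop:spec}, and abbreviate $H^i (\W,-)$ to $H^i (-)$. By Tate duality $H^1 (\g)$ and $H^1 (\g (1))$ have the same dimension. So $\ad (y)$ is injective on $H^1 (\g)$. Consider the exact sequence of $\W$-representations
\[
0 \to \g^y \to \g \to [y,\g] \to 0, \qquad [y,\g] \subset \g (1) .
\]
By Proposition \ref{prop:spec}.b for $i = 0$, the map $H^0 (\g) \to H^0 ([y,\g])$ is surjective. Hence $H^1 (\g^y)$ injects into $H^1 (\g)$. Its image is killed by $\ad (y)$, so $H^1 (\g^y) = 0$. The Euler characteristic vanishes, so $H^0 (\g^y) = 0$ as well. Consequently
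\begin{equation}\label{eq:H0}
\ad (y) : H^0 (\g) \to H^0 (\g (1)) \quad \text{is bijective.}
\end{equation}

Let $(r,N)$ be the Weil--Deligne pair of $\psi$, with $r(\Fr) = \psi (\Fr)$. Let $x \in \g$ be the logarithm of the unipotent part of $r(\Fr)$. It commutes with $r(\W)$ and with $N$ \cite[\S 8.5]{Del}. It also commutes with $y$, which is an eigenvector of $r(\Fr)$. Thus $x \in H^0 (\g^y) = 0$. So $r$ is semisimple, and $\mr{Ad} \circ r \cong \mr{Ad} \circ \lambda$ by Proposition \ref{prop:spec}.a.

The two spaces in \eqref{eq:H0} are the kernels of
\[
\ad (N) : \g^r \to \g (-1)^r \qquad \text{and} \qquad \ad (N) : \g (1)^r \to \g^r .
\]
Up to a sign these maps are transposes of each other for the Killing form, so they have the same rank. Now \eqref{eq:H0} gives $\dim \g^\lambda = \dim \g (1)^\lambda$, and we conclude with Lemma \ref{lem:param}.b.
\end{proof}

\section{The Langlands parameter of a representation}
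\label{sec:5}

Now $\mc G$ is again any connected reductive $F$-group. Let $\mc G^*$ be its quasi-split inner form. Pullback along a homomorphism with commutative kernel and cokernel sends an irreducible representation to a finite direct sum of irreducible representations \cite{Sil}. By Casselman's criteria it preserves temperedness and square-integrability.

\begin{thm}\label{thm:dich}
Let $\mc G$ be semisimple and let $\pi \in \Irr (G)$ be square-integrable. Then one of the following holds:
\enuma{
\item $\lambda_\pi = \lambda_\phi$ for a discrete bounded L-parameter $\phi$;
\item there exists a square-integrable representation $\sigma$ of an inner form of a proper Levi subgroup $\mc H \subset \mc G^*$, such that $\lambda_\pi$ is the image of $\lambda_\sigma$ under ${}^L H \to {}^L G$.
}
\end{thm}
\begin{proof}
Choose an anisotropic maximal torus $\mc T_e \subset \mc G$ and put $\mc G_1 = (\mc G \times \mc T_e) / Z(\mc G)$. This group has derived group $\mc G$, and its centre $\mc T_e$ is connected and anisotropic. The subgroup $T_e G$ has finite index in $G_1$. So $\pi$ occurs in the restriction of some square-integrable $\pi_1 \in \Irr (G_1)$, and $\lambda_\pi$ is the image of $\lambda_{\pi_1}$.

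Since the centre of $\mc G_1$ is connected, $\mc G_1 \cong (\mc G_1^*)_{b_0}$ for a basic $b_0 \in B(G_1^*)$ \cite[Proposition 10.4]{Kot}. We apply Sections \ref{sec:3} and \ref{sec:4} to $\mc G_1^*$. If the hypothesis of Proposition \ref{prop:ext} holds for $\pi_1$, then Theorem \ref{thm:rigid} gives (a).

Otherwise $\lambda_{\pi_1}$ comes from a square-integrable representation $\sigma_1$ of an inner form of a proper Levi subgroup $\mc H_1 \subset \mc G_1^*$. Restrict $\sigma_1$ to the corresponding inner form of $\mc H = \mc H_1 \cap \mc G^*$. Any constituent $\sigma$ satisfies (b).
\end{proof}

\begin{thm}\label{thm:temp}
For every tempered $\pi \in \Irr (G)$ there is a unique bounded $\phi_\pi \in \Phi ({}^L G)$ with infinitesimal character $\lambda_\pi$.
\end{thm}
\begin{proof}
Uniqueness is Lemma \ref{lem:param}.a. We show that $\lambda_\pi$ is tempered, by induction on $\dim \mc G_\der$. Every irreducible tempered representation is a summand of a representation parabolically induced from a square-integrable one. So we may assume that $\pi$ is square-integrable.

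The central character of $\pi$ is unitary, so the image of $\lambda_\pi$ in $(G^\vee / G^\vee_\der) \rtimes \W$ is bounded. In view of Lemma \ref{lem:param}.c, we may replace $\pi$ by a constituent of its restriction to $\mc G_\der (F)$. Now Theorem \ref{thm:dich} applies. In case (a) we are done. In case (b), $\lambda_\sigma$ is tempered by the induction hypothesis, and hence so is $\lambda_\pi$.
\end{proof}

This proves Theorem \ref{thm:A}. By Lemma \ref{lem:param}.a, Theorem \ref{thm:dich} now becomes Theorem \ref{thm:C}.

Let $\pi \in \Irr (G)$ be arbitrary. By the Langlands classification \cite[\S VII.4]{Ren} it is the unique irreducible quotient of a standard module $I_P^G (\tau \otimes \chi)$. Here $\tau \in \Irr (M)$ is tempered, and $\chi : M \to \R_{>0}$ is an unramified character which is strictly positive with respect to $P$. The triple $(P,\tau,\chi)$ is unique up to conjugacy. Let $\hat \chi : \W \to Z(M^\vee)^{\W}$ be the parameter of $\chi$. We define
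\begin{equation}\label{eq:def}
\phi_\pi : \W \times SL_2 (\C) \xrightarrow{\; \hat \chi \, \phi_\tau \;} {}^L M \to {}^L G .
\end{equation}

\begin{thm}\label{thm:map}
The maps $\pi \mapsto \phi_\pi$ have the following properties.
\enuma{
\item The infinitesimal character of $\phi_\pi$ is $\lambda_\pi$.
\item $\pi$ is tempered if and only if $\phi_\pi$ is bounded.
\item For a character $\xi$ of $(\mc G / \mc G_\der)(F)$ we have $\phi_{\pi \otimes \xi} = \hat \xi \phi_\pi$.
}
They are the only maps which satisfy \textup{(a)}, \textup{(b)} and \eqref{eq:def}.
\end{thm}
\begin{proof}
(a) This holds for $\tau$, and $\pi \mapsto \lambda_\pi$ is compatible with twists and with parabolic induction.

(b) Both conditions are equivalent to $\chi = 1$, which forces $P = G$.

(c) Write $\xi = \xi_u |\xi|$ with $\xi_u$ unitary. The Langlands data of $\pi \otimes \xi$ are $(P, \tau \otimes \xi_u, \chi |\xi|)$. The parameters $\phi_{\tau \otimes \xi_u}$ and $\hat \xi_u \phi_\tau$ are bounded and have the same infinitesimal character. By Lemma \ref{lem:param}.a they are conjugate.

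By the same lemma, (a) and (b) determine $\phi_\tau$ for tempered $\tau$. Then \eqref{eq:def} determines every $\phi_\pi$.
\end{proof}

\section{Functoriality}
\label{sec:6}

We write $\Pi_\phi (G) = \{ \pi \in \Irr (G) : \phi_\pi = \phi \}$. Let $\mc S_\phi$ be the component group attached to $\phi$ in \cite[\S 1]{Sol}. For $\eta$ as below, $\mc S_\phi$ is a normal subgroup of $\mc S_{{}^L \eta \circ \phi}$ \cite[\S 5]{Sol}.

\begin{thm}\label{thm:funct}
Let $\eta : \tilde{\mc G} \to \mc G$ be a homomorphism of connected reductive $F$-groups with commutative kernel and cokernel. Let $\phi \in \Phi ({}^L G)$ and put $\tilde \phi = {}^L \eta \circ \phi$.
\enuma{
\item For $\pi \in \Pi_\phi (G)$, the pullback $\eta^* \pi$ is a finite direct sum of members of $\Pi_{\tilde \phi} (\tilde G)$.
\item If $\eta$ is injective, then every member of $\Pi_{\tilde \phi} (\tilde G)$ occurs in $\eta^* \pi$ for some $\pi \in \Pi_\phi (G)$.
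\item If $\eta$ is injective and $\pi \in \Pi_\phi (G)$, then $\dim \End_{\tilde G} (\eta^* \pi)$ divides $[\mc S_{\tilde \phi} : \mc S_\phi]$.
}
\end{thm}
\begin{proof}
(a) Let $(P,\tau,\chi)$ be the Langlands data of $\pi$, and let $\tilde P$ and $\tilde M$ be the inverse images of $P$ and $M$. The map $\eta$ induces an isomorphism of adjoint groups, and hence a bijection $\tilde G / \tilde P \to G / P$. Write $\eta^* \tau = \bigoplus_i \tilde \tau_i$ with $\tilde \tau_i$ irreducible and tempered. Then
\[
\eta^* I_P^G (\tau \otimes \chi) = \bigoplus\nolimits_i I_{\tilde P}^{\tilde G} (\tilde \tau_i \otimes \eta^* \chi) ,
\]
and the summands are standard modules. As $\eta^* \pi$ is completely reducible, each of its constituents $\tilde \pi$ is a quotient of one of these summands. So $\tilde \pi$ has Langlands data $(\tilde P, \tilde \tau_i, \eta^* \chi)$ for some $i$.

The parameters $\phi_{\tilde \tau_i}$ and ${}^L \eta \circ \phi_\tau$ of $\tilde M$ are bounded. Both have the infinitesimal character $\lambda_{\tilde \tau_i} = {}^L \eta \circ \lambda_\tau$. By Lemma \ref{lem:param}.a they are conjugate, and \eqref{eq:def} gives $\phi_{\tilde \pi} = \tilde \phi$.

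(b) The quotient $\mc D = \mc G / \tilde{\mc G}$ is a torus, and $G^\vee \to \tilde G^\vee$ is surjective with kernel $D^\vee$. Any $\tilde \pi \in \Pi_{\tilde \phi} (\tilde G)$ occurs in the restriction of some $\pi' \in \Irr (G)$, because $Z(G) \tilde G$ has finite index in $G$. By (a) we may conjugate $\phi_{\pi'}$ so that ${}^L \eta \circ \phi_{\pi'} = {}^L \eta \circ \phi$. Then $\phi = \hat \xi \phi_{\pi'}$ for a cocycle $\hat \xi : \W \to D^\vee$, which is the parameter of a character $\xi$ of $D$. By Theorem \ref{thm:map}.c, $\pi' \otimes \xi$ lies in $\Pi_\phi (G)$. It has the same pullback as $\pi'$.

(c) By \cite[Lemma 2.4]{HiSa}, $\dim \End_{\tilde G} (\eta^* \pi)$ is the order of the group $X(\pi)$ of characters $\xi$ of $G / \tilde G$ with $\pi \otimes \xi \cong \pi$. As in \cite[\S 4]{Sol}, the formula $s \mapsto s \phi s^{-1} \phi^{-1}$ defines a homomorphism
\[
\mc S_{\tilde \phi} / \mc S_\phi \to H^1 (\W, Z(G^\vee)) \to \Hom (G,\C^\times) .
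\]
Extend $\xi \in X(\pi)$ to $D$. By Theorem \ref{thm:map}.c there exists $s \in G^\vee$ with $s \phi s^{-1} = \hat \xi \phi$. The image of $s$ in $\tilde G^\vee$ centralizes $\tilde \phi$. So $s$ determines an element of $\mc S_{\tilde \phi} / \mc S_\phi$, which maps to $\xi$. Thus $X(\pi)$ is a subquotient of $\mc S_{\tilde \phi} / \mc S_\phi$.
\end{proof}

Part (a) is Borel's conjecture \eqref{eq:Borel}. Together with Theorem \ref{thm:map} it proves Theorem \ref{thm:B}.

\end{document}
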